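# Central Places in General Equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a two-dimensional economy with mobile labor, iceberg shipping costs and increasing returns in cities, where a city may form at any point. On a featureless plain, the equilibrium with the highest welfare is the regular honeycomb of identical cities. This holds for every shipping cost and every strength of increasing returns short of full agglomeration. On a heterogeneous geography, we find the asymptotic number, location and size of cities, and show that almost all market areas become regular hexagons. With several industries, Christaller's nested hierarchy is the best equilibrium on an open set of parameters. All three results follow from a sharp inequality for partitions whose cells may have unequal sizes and curved borders.

## 1 Introduction

This paper derives the hexagonal market areas and the urban hierarchy of central place theory from a general equilibrium model. Christaller [8] and Lösch [18] argued that the tension between scale economies and shipping costs arranges cities on a honeycomb, with the larger cities forming coarser honeycombs inside it. Their arguments compare a few symmetric patterns. Berliant [2] describes the outcome as "a remarkable empirical regularity in search of a formal theory."

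Lanzara and Santacesaria [17] provide a model in which the question can be posed. A continuum of farmers trade with finitely many cities, and market areas are the cells of an additively weighted Voronoi diagram with endogenous weights. Their list of urban sites is given. Their treatment of urban spillovers requires a smallness condition and excludes the usual power specification. We take their model with mobile labor, make urban productivity a power of urban employment, and let every point be a potential site. There are then many equilibria, and we ask which one gives the highest welfare.

We obtain three answers.

1. On a featureless plain, the best equilibrium is the regular honeycomb. This is true whenever urban and rural goods are complements, and for Cobb–Douglas preferences under the no-black-hole condition. In all other cases a single city prevails.
2. On a heterogeneous geography that is large relative to the range of shipping, the best Cobb–Douglas equilibrium is locally a honeycomb. Travel costs determine where cities are, and productivity affects only their sizes.
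3. With several industries, each of Christaller's hierarchies, with any Löschian ratios 3, 4, 7, …, is exactly the best equilibrium on a nonempty open set of parameters.

No symmetry is imposed on the competing equilibria, and this is the source of the difficulty. Increasing returns reward inequality among cities. A larger city also pays more for food and pushes its borders outward, so market areas are bounded by hyperbolas and need not be convex. The classical arguments for hexagons, which count the sides of convex polygons, do not apply.

We therefore work with the level sets of the highest bid for farm output. Each level set is a union of unequal discs, and such a union always decomposes along convex polygons. We prove a sharp bound at every level and integrate. What remains is an inequality in one variable, which we establish by hand for all parameter values.

**Related literature.** When customers use the nearest center and the number of centers is fixed or carries a linear cost, hexagons are optimal by the moment theorem of L. Fejes Tóth [11]; see Bollobás and Stern [4]. Stable and nonuniform versions appear in [10, 13], and [19] applies the theorem to plant location. Centers whose cost is nonlinear in their size are treated by Bourne, Peletier and Theil [6] and by Bourne and Cristoferi [5]. These are the closest results to ours. They cover a restricted range of scale economies and require quadratic transport costs, because otherwise the cells are not convex polygons. Our inequality concerns iceberg costs and covers every degree of increasing returns.

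Two ingredients of our proof have antecedents. Cutting an arrangement of unequal discs into polygons and applying Euler's formula is a classical method for packing and covering [3, 9]. Multipliers that depend on a radius are used by Chen and Xie [7] in a routing problem with assignment to the nearest facility.

In economic geography, hierarchies have been obtained in one dimension [12, 14, 15]. Hexagonal patterns have been obtained as bifurcating equilibria on a prescribed lattice of sites [16]. We know of no earlier proof of global optimality, for the honeycomb or for the hierarchy, in a planar general equilibrium model with cities of endogenous size.

**Structure of the paper.** Section 2 states the geometric inequality and Section 3 describes the economy. Sections 4, 5 and 6 contain the three economic results, and Section 7 lists what remains open. Intermediate results are proved in Appendix A and the theorems in Appendix B.

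## 2 The Honeycomb Inequality

We model a featureless plain by a flat torus $X=\mathbb R^2/\Lambda$, where $\Lambda$ is any lattice. Objects on $X$ are identified with periodic objects in the plane and are counted once per period.

**Definition 1.** A *market system* consists of finitely many cities $s_i\in\mathbb R^2$, distinct modulo $\Lambda$, and measurable sets $\Omega_i\subset\mathbb R^2$ of positive area. The sets $\Omega_i+\lambda$, for all $i$ and all $\lambda\in\Lambda$, are disjoint up to null sets. The *supply* of city $i$ is
$$M_i=\int_{\Omega_i}e^{-|x-s_i|}\,dx .$$

A partition of the torus defines a market system: lift each point to its copy nearest to the city that serves it.

Let $H_h$ be a regular hexagon of inradius $h$ centered at the origin, and put
$$A(h)=2\sqrt3\,h^2,\qquad M(h)=\int_{H_h}e^{-|x|}dx,\qquad \Theta(h)=\frac{A'(h)/A(h)}{M'(h)/M(h)} .$$
The *honeycomb of inradius $h$* is a triangular lattice of cities with spacing $2h$, each serving its Voronoi hexagon.

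**Theorem 1.** *For every $h>0$ and every market system, the deficit*
$$D=\frac{|X|}{A(h)}-\sum_i\Big(\frac{M_i}{M(h)}\Big)^{\Theta(h)}$$
*is nonnegative. It vanishes if and only if the system is a honeycomb of inradius $h$, up to null sets. Moreover, $\Theta$ is an increasing bijection from $(0,\infty)$ onto $(1,\infty)$.*

Thus, for each $\theta>1$, a honeycomb maximizes $\sum_iM_i^\theta$ per unit of area. We also need to know that every local departure from the honeycomb has a cost.

**Definition 2.** A city $s_i$ is *$\varepsilon$-regular* if there is a regular hexagon $H$ of inradius $h$, centered at $s_i$, with two properties:

- $|\Omega_i\triangle H|<\varepsilon$;
- each of the six mirror images of $s_i$ in the sides of $H$ lies within $\varepsilon$ of a city.

**Proposition 2.1.** *Let $h$ range over a compact subset of $(0,\infty)$, and let $\varepsilon,M_0>0$. There are constants $C$ and $R$, independent of the torus and of the market system, such that:*

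*i. at most $CD$ cities with $M_i\ge M_0$ fail to be $\varepsilon$-regular;*

*ii. the points at distance more than $R$ from every city have area at most $CD$.*

*The constant $R$ does not depend on $\varepsilon$ or $M_0$.*

## 3 The Economic Model

### 3.1 Setup

The territory $X$ is a flat torus or the closure of a bounded Lipschitz domain. The travel distance $d(x,s)$ is the infimum of $\int\tau$ along paths from $x$ to $s$. Here $\tau$ is continuous on the plane, bounded, and bounded away from zero.

A population $\bar L$ moves freely between places and occupations. A farmer at $x$ produces $a(x)L^A(x)^{\beta-1}$ units of food, where $L^A$ is the density of farmers and $0<\beta<1$. He trades and consumes in a city $s$ of his choice. A fraction $e^{-\delta d(x,s)}$ of his output arrives there, with $\delta>0$. The urban good is freely traded and is the numeraire. So far this is the model of [17, Section 5].

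Any point can host a city. If a city at $s_i$ has $L_i^M$ workers, each produces
$$y_i=m(s_i)(L_i^M)^\gamma,\qquad\gamma>0,$$
units of the urban good. The functions $a$ and $m$ are positive and continuous. An empty site has zero productivity and attracts no individual worker.

Preferences are CES with elasticity of substitution $1/(1-\alpha)$, where $\alpha<1$. At food price $p$, let $v(p)$ be utility per unit of income and let $\xi(p)$ be the budget share of the urban good. Put $\hat v(p)=pv(p)$. For $\alpha\ne0$ and $\rho=\alpha/(1-\alpha)$,
$$\xi=\frac{p^\rho}{1+p^\rho},\qquad v=\xi^{-1/\rho},\qquad \hat v=(1-\xi)^{-1/\rho}.$$
By $\alpha=0$ we mean Cobb–Douglas preferences, with $\xi=\mu\in(0,1)$ and $v=p^{\mu-1}$.

### 3.2 Equilibrium

**Definition 3.** An *equilibrium* consists of finitely many distinct cities $s_i$, a measurable partition $\{\Omega_i\}$ of $X$, prices $p_i>0$, populations $L_i^M>0$ and $L^A>0$ with total $\bar L$, and a welfare level $\bar V$, such that:

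- every urban worker obtains $\bar V$;
- almost every farmer in $\Omega_i$ obtains $\bar V$ by trading at $s_i$, and no more elsewhere;
- the food market clears in every city.

A *best equilibrium* is one with the highest $\bar V$.

Let $N_i$ be the number of workers and farmers who trade at $s_i$, and set
$$\kappa=\frac{\delta}{1-\beta},\qquad M_i=\int_{\Omega_i}a(x)^{\frac1{1-\beta}}e^{-\kappa d(x,s_i)}dx .$$
These $N_i$ agents face the same prices and have the same utility, so they have the same income. Market clearing therefore says that $L_i^M=\xi_iN_i$, where $\xi_i=\xi(p_i)$. Solving the farmers' welfare condition for $L^A$ and integrating over $\Omega_i$, we find that an equilibrium is characterized by $\sum_i N_i=\bar L$ and
$$\bar V=v(p_i)\,m(s_i)(\xi_iN_i)^\gamma=\hat v(p_i)\Big(\frac{M_i}{(1-\xi_i)N_i}\Big)^{1-\beta},\tag{1}$$
$$i\in\arg\max_j\ \hat v(p_j)e^{-\delta d(x,s_j)}\quad\text{for a.e. }x\in\Omega_i.\tag{2}$$
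Condition (2) is the additively weighted Voronoi rule of [17].

### 3.3 Cobb–Douglas Preferences

For $\alpha=0$, define
$$\chi=(1-\mu)(1-\beta)-\mu\gamma .$$
The *no-black-hole condition* is $\chi>0$. When it holds, put $\theta=(1-\mu)(1-\beta)/\chi$. As $\gamma$ varies, $\theta$ takes every value in $(1,\infty)$. Put also
$$W_s(x)=m(s)^{\frac{\mu}{(1-\mu)(1-\beta)}}a(x)^{\frac1{1-\beta}}e^{-\kappa d(x,s)},\qquad Z_i=\int_{\Omega_i}W_{s_i},\qquad\Phi=\sum_iZ_i^\theta .$$

The geometric mean of the two expressions in (1), with weights $\mu$ and $1-\mu$, does not involve $p_i$. It gives $\bar V=c_0(Z_i^\theta/N_i)^\chi$, where $c_0$ depends only on $\mu,\beta,\gamma$. Hence
$$N_i=\bar L\,Z_i^\theta/\Phi,\qquad \bar V=c_0(\Phi/\bar L)^\chi.\tag{3}$$
By (1), $\hat v(p_i)^{1/(1-\beta)}$ is proportional to $N_i/M_i$. So (2) becomes
$$i\in\arg\max_j\ Z_j^{\theta-1}W_{s_j}(x)\quad\text{for a.e. }x\in\Omega_i.\tag{4}$$

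**Proposition 3.1.** *Let $\alpha=0$ and $\chi>0$. On every geography, $\Phi$ attains its maximum over all finite sets of cities and all partitions. After cities with $Z_i=0$ are discarded, the maximizers are exactly the best equilibria.*

## 4 Equilibrium on a Featureless Plain

### 4.1 Optimality of the Honeycomb

Let $X$ be a flat torus, let $a=m=\tau=1$, and let $\ell=\bar L/|X|$ be the population density.

**Theorem 2.** *Suppose that $\alpha<0$, or that $\alpha=0$ and $\chi>0$. There are numbers $h^*$ and $V^*$, depending on $\ell$ and the other parameters but not on the torus, such that every equilibrium satisfies $\bar V\le V^*$. Equality holds if and only if the equilibrium is a honeycomb of inradius $h^*/\kappa$. This honeycomb is an equilibrium on every torus that carries it. For $\alpha=0$, the number $h^*$ solves $\Theta(h^*)=\theta$.*

In the Cobb–Douglas case, the distance between neighboring cities is $2(1-\beta)\Theta^{-1}(\theta)/\delta$. It rises with the spillover $\gamma$, falls with the shipping cost, and does not depend on population.

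### 4.2 Discussion

The hypothesis of Theorem 2 cannot be weakened. In the remaining cases no spacing is optimal independently of the torus. To see this, dilate the torus while keeping $\ell$ fixed.

If $\alpha=0$, then $\bar V=c_0N_i^{-\chi}M_i^{(1-\mu)(1-\beta)}$ for any sign of $\chi$. For $\chi=0$, a single city is strictly best. For $\chi<0$, the welfare of a single city tends to infinity.

If $\alpha>0$, consider a single city, so that $N_1=\bar L$ and $M_1\le2\pi/\kappa^2$. For large $\bar L$, the first expression in (1) exceeds the second at $\xi=1/2$. The order is reversed as $\xi\to1$. So there is an equilibrium with $\xi>1/2$, and its welfare is at least $(\bar L/2)^\gamma$, which again tends to infinity.

## 5 Equilibrium on a Heterogeneous Geography

Now let $X$ be the closure of a bounded Lipschitz domain, with arbitrary $a$, $m$ and $\tau$. Assume $\alpha=0$ and $\chi>0$. We let $\delta\to\infty$, so that the territory becomes large relative to the range of shipping. Write $h^*=\Theta^{-1}(\theta)$ and
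$$z(x)=\frac{m(x)^{\frac{\mu}{(1-\mu)(1-\beta)}}a(x)^{\frac1{1-\beta}}}{\tau(x)^2},\qquad I=\int_Xz^\theta\tau^2\,dx .$$

**Theorem 3.** *For any choice of best equilibria, the following hold as $\kappa\to\infty$.*

*i. (Welfare.) $\kappa^{2\theta-2}\Phi\to I\,M(h^*)^\theta/A(h^*)$, which determines $\bar V$ through (3).*

*ii. (Number and location.) The counting measure of the cities, divided by $\kappa^2$, converges weakly to $\tau(x)^2dx/A(h^*)$ on $X$.*

*iii. (Shape and size.) Fix $\varepsilon>0$. For all but $o(\kappa^2)$ cities, the set $\kappa\tau(s_i)(\Omega_i-s_i)$ differs from a rotation of $H_{h^*}$ by a set of area less than $\varepsilon$, and*
$$\left|\frac{\kappa^2I\,N_i}{\bar L\,A(h^*)\,z(s_i)^\theta}-1\right|<\varepsilon .$$

In the limit, a fertile or productive region has larger cities but no more of them. A rugged region has more cities, and they are smaller.

## 6 The Urban Hierarchy

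### 6.1 Setup

Return to the featureless torus, and let there be $J$ industries. Industry $j$ is a copy of the Cobb–Douglas economy. It has its own rural resource, spread uniformly, and its own parameters $\mu_j,\beta_j,\gamma_j,\delta_j$, with $\chi_j>0$. The Cobb–Douglas composite of its urban and rural outputs is now a freely traded final good, in the spirit of [17, Appendix D.3]. Consumers have Cobb–Douglas preferences over the final goods, with shares $\nu_j>0$. Labor moves freely between industries.

Each industry has its own set of cities $S_j$ and its own market areas. A city whose highest industry is $j$ needs $\varphi_1+\dots+\varphi_j$ workers to run its infrastructure, where each $\varphi_k>0$. Infrastructure thus employs
$$F=\sum_j\varphi_j\,\#\bigcup_{k\ge j}S_k<\bar L$$
workers, who are paid from a uniform head tax. We do not require the sets $S_j$ to be nested, or even to meet.

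An equilibrium consists of an equilibrium of each industry, with a common wage and with clearing markets for final goods. Take the wage as numeraire. Industry $j$ then employs $\nu_j(\bar L-F)$ people, and its price is the reciprocal of the quantity $\bar V$ that (3) gives for that industry. Disposable income is $1-F/\bar L$. With $\omega_j=\nu_j\chi_j$ and $\omega_0=1-\sum_j\omega_j>0$, welfare therefore satisfies
$$\log\bar V=\text{const}+\sum_j\omega_j\log\frac{\Phi_j}{|X|}+\omega_0\log\Big(\ell-\frac F{|X|}\Big),\tag{5}$$
with a constant independent of the torus.

### 6.2 Optimality of Christaller's System

Fix *Löschian numbers* $K_1,\dots,K_{J-1}$, that is, positive integers of the form $u^2+uv+v^2$ with $u,v\in\mathbb Z$. They are the indices of the triangular sublattices of a triangular lattice. In a *Christaller hierarchy*, industry $j$ forms a honeycomb of inradius $h_j$, with $h_{j+1}=\sqrt{K_j}\,h_j$ and $S_1\supset\dots\supset S_J$. By symmetry, any such hierarchy with $F<\bar L$ is an equilibrium.

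Evaluate (5) on nested honeycombs. Its formal derivative with respect to the log density of the cities in $S_j$ is
$$e_j=\omega_j\Big(1-\frac{\theta_j}{\Theta(\kappa_jh_j)}\Big)-\omega_0\,\frac{\varphi_j/A(h_j)}{\ell-\sum_k\varphi_k/A(h_k)} .$$
Let the $h_j$ grow in proportion over the range where the last denominator is positive. Then $\sum_je_j$ increases strictly from $-\infty$ to a positive limit. So there is a unique scale $(h_1^*,\dots,h_J^*)$ at which
$$\sum_je_j=0,\tag{6}$$
and it depends continuously on the parameters. Let $V^*$ be the corresponding welfare.

Call a parameter vector *matched* if every $e_j$ vanishes at this scale. Whatever the other parameters, suitable infrastructure costs make it matched. Indeed, take $h_1$ so large that every $g_j=\omega_j(1-\theta_j/\Theta(\kappa_jh_j))$ is positive, and set $\varphi_j=\ell A(h_j)g_j/(\omega_0+\sum_kg_k)$.

**Theorem 4.** *Every matched parameter vector has an open neighborhood on which the following holds, for all flat tori. Every equilibrium satisfies $\bar V\le V^*$, with equality if and only if it is a Christaller hierarchy with inradii $h_1^*,\dots,h_J^*$.*

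Away from the matched vectors, each industry would prefer a slightly different spacing. The theorem says that the ratios nevertheless stay exactly equal to the integers $K_j$, however large the plain.

### 6.3 Discussion

Let $n_j=\#S_j$. In the optimal hierarchy, a city whose highest industry is $j$ has industrial employment $(\bar L-F)\sum_{k\le j}\mu_k\nu_k/n_k$.

Suppose that $\mu_k\nu_k$ does not depend on $k$, and that all $K_j=K\ge3$. Then exactly $n_j$ cities are at least this large. The product of size and $n_j$ varies across levels by a factor of less than $K/(K-1)$. This is Zipf's law in the form that Beckmann [1] obtained from an assumed hierarchy.

## 7 Conclusions

With increasing returns and a free choice of sites, the market area model produces Lösch's honeycomb and Christaller's hierarchy as its best equilibria. It also gives explicit laws for cities on a heterogeneous geography.

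Several questions remain open. We select equilibria by welfare, and do not claim that migration leads to the best one. Theorem 3 is proved only for Cobb–Douglas preferences. Theorem 4 does not describe parameters far from the matched ones. Finally, urban goods are traded freely throughout.

## Appendix A. Intermediate Results and Proofs

Notation introduced in A.1–A.3 is used only there and in B.1.

### A.1 Unions of Unequal Discs

For $0<p<1$ and $n\ge3$, let $k_n=\pi-n\arctan(p\tan(\pi/n))$.

**Lemma A.1.** *If $Q$ is a convex $n$-gon and $B$ is a disc of radius $r$, then*
$$|B\cap Q|\le p|Q|+k_nr^2 .$$
*Let $n=6$ and $r=1$, and let $p$ stay in a compact subset of $(0,1)$. As the slack tends to zero, the vertices of $Q$ approach those of a regular hexagon concentric with $B$, of inradius $\cos\arctan(p/\sqrt3)$.*

*Proof.* Suppose first that the center of $B$ is interior to $Q$. Cut $Q$ into $n$ triangles with apex at the center, and let $\Delta$ be one of them, with apex angle $2x$.

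Choose coordinates and a unit of length so that the apex is the origin and the angle bisector meets the base at $(1,0)$. The base has endpoints $(u_\pm,\pm u_\pm\tan x)$ with $1/u_++1/u_-=2$. Shrink the base about $(1,0)$ by the factor $p$. The new endpoints make angles $\psi_\pm$ with the bisector, where
$$\cot\psi_\pm=\frac{p+(1-p)/u_\pm}{p\tan x}.$$
These two numbers have mean $1/(p\tan x)$. Since $\operatorname{arccot}$ is strictly convex on $(0,\infty)$, we get $\psi_++\psi_-\ge2\arctan(p\tan x)$, with equality only if $u_\pm=1$.

The triangle over the shrunken base has area $p|\Delta|$. The rest of $B\cap\Delta$ lies in two sectors of total angle $2x-\psi_+-\psi_-$. Hence
$$|B\cap\Delta|\le p|\Delta|+r^2\big(x-\arctan(p\tan x)\big).$$
Equality requires that $\Delta$ be isosceles and that the shrunken base end on $\partial B$.

The function in parentheses has derivative $1-p/(1-(1-p^2)\sin^2x)$, so it is strictly concave on $[0,\pi/2]$. The half-angles $x$ sum to $\pi$, and Jensen's inequality gives the bound.

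If the center lies on $\partial Q$, the bound follows by continuity. If it lies outside $Q$, moving it to the nearest point of $Q$ does not decrease $|B\cap Q|$.

For the second claim, convexity in $p$ gives $k_6\ge\frac{3\sqrt3}2(1-p)$. If the center is not interior, then $|B\cap Q|-p|Q|\le\frac\pi2(1-p)$. So along a sequence with vanishing slack, the center is eventually interior. Strict concavity and strict convexity then force $x\to\pi/6$ and $u_\pm\to1$ in each triangle. The areas are bounded, because $p|Q|\le\pi+o(1)$. Along a subsequence, the six triangles therefore converge to equilateral triangles attaining equality, and these have the stated altitude. ∎

Define $\zeta_n=\pi(1-p)-k_n$, and
$$\Gamma(w)=\tfrac32w^2\quad(w\le0),\qquad \Gamma(w)=15w^2\quad(w>0).$$

**Lemma A.2.** *Let $t>0$. Take finitely many discs $B_i$ with radii $r_i=t+w_i>0$ and centers distinct modulo $\Lambda$. The area they cover on $X$ is at most*
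$$p|X|+\sum_i\big(k_6r_i^2+\zeta_6\Gamma(w_i)\big).$$

*Proof. Step 1.* Differentiating $\arctan(p\tan x)-px$ shows that
$$\zeta_n=p(1-p^2)\,n\int_0^{\pi/n}\frac{dx}{\cot^2x+p^2}>0 .$$
The integrand divided by $\sin^2x$ is increasing, and divided by $\tan^2x$ it is decreasing. So $b_n=\zeta_n/\zeta_6$ satisfies
$$b_n\ge\frac{\pi-\frac n2\sin\frac{2\pi}n}{\pi-\frac{3\sqrt3}2}\quad(n\le6),\qquad b_n\ge\frac{n\tan\frac\pi n-\pi}{2\sqrt3-\pi}\quad(n\ge6).$$
We claim that for all $y\ge0$,
$$(1-b_n)y^2-\Gamma(y-1)\le0.3\,(n-6),\tag{7}$$
with a margin of at least $0.004$ when $n\ne6$.

The case $n=6$ is trivial. Otherwise, replace $b_n$ by the lower bound $b$ in the table and maximize over $y$. For $b>1$ the maximum is $-1.5(b-1)/(b+0.5)$. For $b<1$ it is $15(1-b)/(14+b)$.

| $n$ | 3 | 4 | 5 | 7 | 8 | 9 | $\ge10$ |
|---|---|---|---|---|---|---|---|
| $b$ | 3.3 | 2.1 | 1.4 | 0.71 | 0.5 | 0.4 | 0 |
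| maximum at most | −0.907 | −0.63 | −0.315 | 0.296 | 0.52 | 0.63 | 1.08 |

This proves (7).

*Step 2.* Assign each point of the plane to the disc, among all translates, that minimizes $|x-s_i|^2-r_i^2$. The cells $Q_i$ with nonempty interior are convex polygons that tile the plane edge to edge. The union of the discs meets $Q_i$ in $B_i\cap Q_i$. Every vertex has degree at least three, so Euler's formula on the torus gives $\sum(n_i-6)\le0$, where $n_i$ is the number of sides of $Q_i$.

Lemma A.1 and (7), with $y=r_i/t$, give
$$|B_i\cap Q_i|\le p|Q_i|+k_{n_i}r_i^2\le p|Q_i|+k_6r_i^2+\zeta_6\Gamma(w_i)+0.3\,\zeta_6t^2(n_i-6).\tag{8}$$
Now sum over these cells. A disc whose cell has empty interior only adds a positive term to the claimed bound. ∎

### A.2 An Inequality in One Variable

Fix $h$, and let $\bar h=2h/\sqrt3$. Let $T\in[h,\bar h]$ be the distance from the center of $H_h$ to its boundary in a uniformly random direction. For $h<t<\bar h$, put
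$$\psi(t)=\arccos(h/t),\qquad p(t)=\sqrt3\tan\psi(t).$$
Then $\Pr(T\le t)=6\psi/\pi$ and $p(t)=\mathbb E[T^2;T\le t]/\mathbb E[T^2]$. With $p=p(t)$ in A.1, we have
$$k_6=\pi\Pr(T>t),\qquad\zeta_6=\zeta(t):=6\psi-\pi\sqrt3\tan\psi .$$
Define
$$P(r)=\frac12\int_0^{\max(r,0)}u^2e^{-u}du,\qquad f(w)=\mathbb E\,P(T+w),\qquad\sigma=\frac{f'(0)}{f(0)},\qquad Y=\int_h^{\bar h}e^{-t}\zeta(t)\,dt .$$
For $r>0$ we have $P(r)=e^{-r}\sum_{k\ge3}r^k/k!$. Therefore
$$g_0(r):=\frac{P(r)}{P'(r)}=\frac r3+\frac{r^2}{12}+\frac{r^3}{60}+\cdots,\qquad g_0(h)\le\frac1\sigma\le g_0(\bar h).\tag{9}$$

**Lemma A.3.**

*i. If $w\le-5h/8$, then $P(\bar h+w)<f(0)e^{\sigma w}$.*

*ii. If $w\ge-5h/8$ and $w\ne0$, then $2\pi e^w\big(f(0)e^{\sigma w}-f(w)\big)>Y\,\Gamma(w)$.*

*Proof of i.* We may assume $r=\bar h+w>0$. Put $u=-w/h\ge5/8$. Since $u+e^{-u}\ge\frac58+e^{-5/8}>1.16>2/\sqrt3$, we have $r/h<e^{-u}$. The ratio $g_0(s)/s$ is increasing, so
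$$\log\frac{P(h)}{P(r)}=\int_r^h\frac{ds}{g_0(s)}\ge\frac h{g_0(h)}\log\frac hr>\sigma hu=-\sigma w .$$
Finally, $f(0)\ge P(h)$.

*Proof of ii. Step 1: the right side.* Let $q=\mathbb Ee^{-T}$. Since $\tan\psi\ge\psi$, we have $\zeta(t)\le(1-\pi\sqrt3/6)\,\pi\Pr(T\le t)$. This gives $Y\le0.0932\,\pi q$.

The maximum of $\zeta$ is attained at $\sec^2\psi=2\sqrt3/\pi$ and is less than $0.118$. The distribution function of $T$ is concave on $[h,\bar h]$, so the uniform average of $e^{-t}$ on this interval is at most $q$. This gives $Y\le0.118\cdot0.155\,hq$. Together,
$$\frac{3Y}{4\pi}\le q\,\min(0.0044\,h,\ 0.07).\tag{10}$$

*Step 2: growth of $g=f/f'$.* For $s\ge-5h/8$, let $I_k(s)=\mathbb E[e^{-T}(T+s)^k]$. Then
$$e^sf'(s)=\frac{I_2}2,\qquad g(s)=\sum_{k\ge3}\frac2{k!}\frac{I_k}{I_2},\qquad\Big(\log\frac{I_k}{I_2}\Big)'=k\frac{I_{k-1}}{I_k}-2\frac{I_1}{I_2}.$$
In this range $(\bar h+s)/(h+s)<\sqrt2$. So for $k\ge4$, the last expression is at least $(4-2\sqrt2)/(\bar h+s)$.

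For $k=3$ we use Kantorovich's inequality: a random variable $\mathcal V$ with values in $[v_0,v_1]\subset(0,\infty)$ satisfies $\mathbb E[\mathcal V]\,\mathbb E[1/\mathcal V]\le(v_0+v_1)^2/(4v_0v_1)$. Apply it to $T+s$ under the weight $e^{-T}(T+s)^2$. It gives $I_1I_3/I_2^2\le1.031$, so the expression is at least $0.93\,I_2/I_3\ge0.93/(\bar h+s)$.

Hence $(\log g)'\ge0.93/(\bar h+s)$. Integrating, and using $0.93/\bar h>0.8/h$, we obtain
$$\frac{g(s)}{g(0)}-1\ge\frac{0.8\,s}{h+s}\quad(s\ge0),\qquad 1-\frac{g(-s)}{g(0)}\ge\frac{0.8\,s}h\quad(0\le s\le5h/8).\tag{11}$$

*Step 3: the left side.* Put $b=1+\sigma$. Differentiating $e^{-\sigma s}f(s)$ and using $\sigma=1/g(0)$ gives
$$L(w):=e^w\big(f(0)e^{\sigma w}-f(w)\big)=\int_0^we^{b(w-s)}\,\frac{I_2(s)}2\Big(\frac{g(s)}{g(0)}-1\Big)ds .$$
Note that $I_2(s)\ge q(h+s)^2$. For $w>0$, (11) gives $L(w)\ge0.2\,qhw^2$, whereas $Y\Gamma(w)/2\pi\le0.044\,qhw^2$ by (10).

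For $w=-x$ with $0<x\le5h/8$, we have $I_2\ge q(3h/8)^2$. So (11) gives
$$L(-x)\ge0.05625\,qh\int_0^xe^{-b(x-s)}s\,ds\ge qx^2\,\frac{0.05625\,h}{2+bx}.$$
The last step uses $e^{-u}-1+u\ge u^2/(2+u)$ for $u\ge0$.

If $h\le14$, then (9) gives $\sigma h\le3$, so $2+bx\le12.625$. The last fraction then exceeds $0.00445\,h$.

If $h\ge14$, then (9) gives $\sigma h\le0.21$, so $2+bx\le0.78\,h$. The last fraction then exceeds $0.072$.

In both cases, (10) yields $L(-x)>3Yx^2/4\pi$. ∎

### A.3 A Lower Bound for the Deficit

Let $c=\mathbb E[T^2e^{-T}]/\mathbb E[T^2]$. Polar coordinates give
$$A(h)=\pi\mathbb E[T^2],\qquad M(h)=2\pi\big(f(0)+f'(0)\big),\qquad \tfrac12hM'(h)=2\pi f'(0)=cA(h).$$
In particular $\Theta(h)=1+1/\sigma$. Integration by parts gives $c=e^{-\bar h}+\int_h^{\bar h}e^{-t}p(t)\,dt$.

Given a market system, define the weights $w_i=\sigma^{-1}\log(M_i/M(h))$. Then
$$(M_i/M(h))^{\Theta(h)}=e^{(1+\sigma)w_i},\qquad e^{w_i}M_i=M(h)\,e^{(1+\sigma)w_i}.$$
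Call a city *major* if $w_i\ge-5h/8$, and *minor* otherwise. Let $U(x)$ be the largest of $e^{-\bar h}$ and the bids $e^{w_i-|x-s_i|}$ of all major cities and their translates. Let $\Omega_0$ be the unassigned part of $X$, and put
$$E_0=\int_{\Omega_0}U+\sum_i\int_{\Omega_i}\big(U-e^{w_i-|x-s_i|}\big)_+\,dx .$$
Only a minor city can bid above $U$. The integral of its excess bid is at most
$$\int_{\mathbb R^2}\big(e^{w_i-|x|}-e^{-\bar h}\big)_+dx=2\pi e^{w_i}P(\bar h+w_i).$$
Therefore
$$\sum_ie^{w_i}M_i\le\int_XU-E_0+\sum_{\rm minor}2\pi e^{w_i}P(\bar h+w_i).\tag{12}$$

Next,
$$\int_XU=e^{-\bar h}|X|+\int_{-\infty}^{\bar h}e^{-t}\,\big|\{U>e^{-t}\}\big|\,dt .$$
The set $\{U>e^{-t}\}$ is the union of the discs of radii $(t+w_i)_+$ about the major cities. For $t\le h$, bound its area by the sum of the areas of the discs. For $h<t<\bar h$, apply Lemma A.2 with $p=p(t)$, and call the slack $E(t)\ge0$. Since
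$$\int_{\mathbb R} e^{-t}\,\pi\Pr(T>t)\,(t+w)_+^2\,dt=2\pi e^wf(w),$$
we obtain
$$\int_XU\le c|X|+\sum_{\rm major}\big(2\pi e^{w_i}f(w_i)+Y\Gamma(w_i)\big)-\int_h^{\bar h}e^{-t}E(t)\,dt.\tag{13}$$

Each city contributes one term, to the right side of either (12) or (13). Write this term as $2\pi f(0)e^{(1+\sigma)w_i}-G(w_i)$. By Lemma A.3, $G(0)=0$, and $G$ has a positive lower bound on every compact set not containing $0$. This bound is locally uniform in $h$. Combining (12) and (13) with $M(h)-2\pi f(0)=cA(h)$ gives
$$cA(h)\,D\ \ge\ E_0+\int_h^{\bar h}e^{-t}E(t)\,dt+\sum_iG(w_i)\ \ge\ 0.\tag{14}$$

**Proof of Proposition 2.1.** Since $M_i\le2\pi$, the weights are bounded above. Choose $R$ so that all bids at distance at least $R$ are below $e^{-\bar h}/2$. At a point farther than $R$ from every city, the integrand of $E_0$ is at least $e^{-\bar h}/2$. This proves *ii*.

For *i*, fix constants $0<\eta\ll\varepsilon'\ll\varepsilon$. Cities that are major or have $M_i\ge M_0$ have weights in a compact set. By (14), all but $O(D)$ of them have $|w_i|\le\eta/4$, and in particular are major.

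Again by (14), there is a $t$ in the middle third of $(h,\bar h)$ with $E(t)=O(D)$. Consider the cells $Q_i$ of Lemma A.2 at this level. The quantity $E(t)$ is at least the sum of the slacks in (8), plus $k_6r_i^2$ for each cell with empty interior.

Call a major city *good* if $|w_i|\le\eta$ and $Q_i$ is a hexagon whose vertices are within $\eta$ of those of a regular hexagon $H$ of inradius $h$ centered at $s_i$. By the margin in (7) and the second part of Lemma A.1, all but $O(D)$ major cities are good.

Good cells have six sides, and $\sum(n_i-6)\le0$. So the remaining cells have $O(D)$ sides in total, and all but $O(D)$ good cities have six good neighbors. Take such a city. The side it shares with a neighbor is perpendicular to the segment joining the two cities, and lies at distance $h+O(\eta)$ from each. So its neighbors are within $O(\eta)$ of its six mirror images.

It remains to control $\Omega_i$. Let $H'$ be $H$ dilated about $s_i$ by the factor $1+\varepsilon'$. A point outside $H'$ is either at distance at least $R$ from $s_i$, or closer to a mirror image than to $s_i$ by a margin depending on $\varepsilon'$. Since $\eta\ll\varepsilon'$, the function $U-e^{w_i-|x-s_i|}$ is bounded below by a positive constant outside $H'$.

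As $E_0=O(D)$, all but $O(D)$ of these cities satisfy $|\Omega_i\setminus H'|\le\varepsilon'$. For them,
$$M(h)-O(\eta)\le M_i\le M(h)+O(\varepsilon')-e^{-2\bar h}|H'\setminus\Omega_i| .$$
Thus $|\Omega_i\triangle H|=O(\varepsilon')<\varepsilon$. ∎

### A.4 Rigidity and Counting

**Lemma A.4.** *Let $S\subset\mathbb R^2$ be nonempty, with mutual distances at least $2h$. Suppose each of its points is the center of a regular hexagon of circumradius $2h$ with vertices in $S$. Then $S$ is a triangular lattice of spacing $2h$.*

*Proof.* Let $s'$ be a vertex of the hexagon about $s$. Then $s$ is a vertex of the hexagon about $s'$, since otherwise it would be closer than $2h$ to one. So the two hexagons are parallel. By induction, $S$ contains a triangular lattice, and there is no room for another point. ∎

**Lemma A.5.** *Fix a positive integer $K$, a number $R>0$, and a compact range for $h$. There are $\varepsilon,C>0$ with the following property.*

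*Take two market systems on the same torus, with sets of cities $S$ and $S'$. Measure regularity with inradius $h$ in the first and $\sqrt K h$ in the second. Call a city a defect if it is not $\varepsilon$-regular or belongs to $S'\setminus S$. Let $\mathcal B$ be the number of defects plus the area of the set of points farther than $R$ from $S'$. Then*
$$|\#S-K\,\#S'|\le C\mathcal B .$$

*Proof.* Market areas are disjoint. So as $\varepsilon\to0$, regular cities of $S$ are at least $2h-o(1)$ apart, and those of $S'$ are at least $2\sqrt Kh-o(1)$ apart.

Call a city *deep* if there is no defect within distance $1/\varepsilon$ of it, and there is a point of $S'$ within distance $R+h$. Each defect is near boundedly many regular cities. Regular cities that violate the second condition are centers of disjoint discs of radius $h/2$, all farther than $R$ from $S'$. So for fixed $\varepsilon$, all but $O(\mathcal B)$ cities are deep.

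Put $R_1=10(R+\sqrt Kh)$. Choose $\eta>0$ so that distinct distances up to $2R_1$ in a triangular lattice of spacing $2h$ differ by at least $10\eta$.

We claim that for small $\varepsilon$, the pair $(S,S')$ agrees with an exact nested pair of triangular lattices within distance $R_1$ of any deep city, up to displacements of at most $\eta$. The spacings of these lattices are $2h$ and $2\sqrt Kh$. If the claim fails, take counterexamples with $\varepsilon\to0$, centered at the deep city. By separation, a subsequence converges locally to sets $S_\infty\supset S'_\infty\neq\emptyset$. Lemma A.4 applies to both, which is a contradiction.

Now let each deep city of $S$ share one unit equally among those cities of $S'$ whose distance from it is within $5\eta$ of the smallest. By the choice of $\eta$, the recipients correspond exactly to its nearest coarse points in the exact pattern. In an exact pattern, all coarse points receive the same amount, by translation invariance. This amount is $K$, the ratio of the densities.

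Therefore a deep city of $S'$ receives exactly $K$ if all cities within $R_1/3$ of it are deep. Only $O(\mathcal B)$ cities of $S'$ fail this test, and each receives a bounded amount. The total sent is $\#S-O(\mathcal B)$, which proves the lemma. ∎

### A.5 Proof of Proposition 3.1

For $n$ sites $s_i$, not necessarily distinct, and numbers $y_i\ge0$, let
$$\Psi(s,y)=\theta\int_X\max_iy_i^{\theta-1}W_{s_i}(x)\,dx-(\theta-1)\sum_iy_i^\theta .$$
We use the identity $Z^\theta=\max_{y\ge0}\{\theta y^{\theta-1}Z-(\theta-1)y^\theta\}$, where the maximum is at $y=Z$.

Every partition satisfies $\Phi\le\Psi(s,Z)$, with equality exactly when (4) holds. Conversely, $\Psi(s,y)$ is at most the value of $\Phi$ on a partition that realizes the maximum under the integral. The $Z_i$ are bounded and $\Psi$ is continuous. So $\Phi$ attains its maximum for each $n$, and every maximizer satisfies (4).

Call a city active if $Z_i>0$. Active cities of a maximizer are distinct, since merging two at the same site raises $\Phi$. The kernel $W$ is bounded above and away from zero, so by (4) the ratios of the active $Z_i$ are bounded independently of $n$. Their sum is also bounded. With $n'$ active cities, it follows that $\Phi\le C(n')^{1-\theta}$. But $\Phi$ is at least its value for a single city, so $n'$ is bounded independently of $n$.

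The overall maximum is therefore attained. Each maximizer is an equilibrium by (4), and the conclusion follows from (3). ∎

## Appendix B. Proofs of the Main Theorems

### B.1 Proof of Theorem 1

Inequality (14) gives $D\ge0$, and a honeycomb of inradius $h$ has $D=0$.

Suppose $D=0$. By Proposition 2.1, every city is $\varepsilon$-regular for every $\varepsilon$. So each market area is a regular hexagon of inradius $h$ centered at its city, and the six mirror images are cities. Lemma A.4 identifies the honeycomb.

Apply what we have proved to a honeycomb of inradius $h'\ne h$. This gives
$$\Theta(h)\log\frac{M(h')}{M(h)}<\log\frac{A(h')}{A(h)} .$$
Exchanging $h$ and $h'$ and adding shows that $\Theta$ is strictly increasing. By (9), $1+g_0(h)\le\Theta(h)\le1+g_0(\bar h)$. Since $\Theta$ is continuous, its range is $(1,\infty)$. ∎

### B.2 Proof of Theorem 2

For $\alpha=0$, rescale lengths by $\kappa$ and combine (3) with Theorem 1. The honeycomb satisfies (4) by symmetry.

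Let $\alpha<0$, so that $-1/\rho>1$. Put $r_1=\gamma-1/\rho>0$ and $r_2=\beta-1-1/\rho>0$. Then (1) reads
$$\xi_i=\big(\bar VN_i^{-\gamma}\big)^{1/r_1},\qquad1-\xi_i=\big(\bar V(N_i/M_i)^{1-\beta}\big)^{1/r_2}.\tag{15}$$

For a honeycomb of inradius $h/\kappa$, take $N_i=\ell A(h)/\kappa^2$ and $M_i=M(h)/\kappa^2$. Adding the two equations determines a unique welfare level $V(h)$, which is smooth in $h$. This gives an equilibrium, since (2) holds by symmetry.

By (15), $V(h)\le\min\{N_i^\gamma,(M_i/N_i)^{1-\beta}\}$. So $V(h)\to0$ as $h\to0$ and as $h\to\infty$. Let $h^*$ be a maximizer, and write $V^*,N^*,M^*,\xi^*$ for the corresponding values.

Concavity of the logarithm gives
$$\xi^*\log\frac{\xi_i}{\xi^*}+(1-\xi^*)\log\frac{1-\xi_i}{1-\xi^*}\le0 .$$
Put $c_1=\xi^*/r_1$ and $c_2=(1-\xi^*)/r_2$. By (15), every city of every equilibrium satisfies
$$(c_1+c_2)\log\frac{\bar V}{V^*}\le c_2(1-\beta)\log\frac{M_i}{M^*}-\big(c_2(1-\beta)-c_1\gamma\big)\log\frac{N_i}{N^*}.$$
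Along the honeycombs this is an equality at $h^*$, so the two sides have the same derivative there. Since $V'(h^*)=0$, we get $c_2(1-\beta)-c_1\gamma=c_2(1-\beta)/\Theta(h^*)$. Hence, for a constant $c_3>0$,
$$\Big(\frac{\bar V}{V^*}\Big)^{c_3}\frac{N_i}{N^*}\le\Big(\frac{M_i}{M^*}\Big)^{\Theta(h^*)} .$$
Sum over $i$, using $\sum_iN_i/N^*=\kappa^2|X|/A(h^*)$. Theorem 1, on the torus rescaled by $\kappa$, gives $\bar V\le V^*$, with equality only for the honeycomb.

Conversely, suppose an equilibrium has the market areas of this honeycomb. Then (2) forces equal prices, and (15) forces equal populations. Its welfare is therefore $V^*$. ∎

### B.3 Proof of Theorem 3

Positive constants $c$ and $C$ do not depend on $\kappa$, which is large.

*Step 1: bounds on every city.* Clearly $Z_i\le C\kappa^{-2}$. Let $u=\max_iZ_i^{\theta-1}W_{s_i}$. By A.5, adding a site $x$ with any $y\ge0$ cannot raise $\Psi$. Thus
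$$\theta\int_X\big(y^{\theta-1}W_x-u\big)_+\le(\theta-1)y^\theta .$$
The part of $X$ within $1/\kappa$ of $x$ has area at least $c\kappa^{-2}$, because the boundary is Lipschitz. On this set, $W_x\ge c$ and $u\le Cu(x)$. Taking $y$ to be a small constant times $\kappa^{-2}$, we get $u(x)\ge c\kappa^{-2(\theta-1)}$ for every $x$.

By (4), $u=Z_i^{\theta-1}W_{s_i}$ almost everywhere on $\Omega_i$. Consequently
$$Z_i\ge c\kappa^{-2},\qquad|x-s_i|\le C/\kappa\quad\text{for a.e. }x\in\Omega_i.\tag{16}$$
At such distances, $\kappa d(x,s)=\kappa\tau(s)|x-s|+o(1)$ uniformly, because nearly shortest paths stay within $O(1/\kappa)$ of $s$.

*Step 2: lower bound.* Take a grid of half-open squares $Q$ of side $r$, and pick $x_Q\in Q\cap X$ in each square that meets $X$. In each square contained in $X$, place those cells of a honeycomb of inradius $h^*/(\kappa\tau(x_Q))$ that fit. Attach the remaining land to any city. Letting $\kappa\to\infty$ and then $r\to0$, Proposition 3.1 gives
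$$\liminf\kappa^{2\theta-2}\Phi\ge I\,M(h^*)^\theta/A(h^*).$$

*Step 3: upper bound.* By (16), the market areas of the cities in $Q$ lie in a square of side $r+2C/\kappa$. Rescale this square by $\kappa\tau(x_Q)$ and repeat it periodically. We obtain a market system with supplies $M_i'$, and with deficit $D_Q$ relative to $h^*$:
$$\sum_{s_i\in Q}\Big(\frac{M_i'}{M(h^*)}\Big)^\theta=\frac{\tau(x_Q)^2(\kappa r+2C)^2}{A(h^*)}-D_Q.\tag{17}$$
For large $\kappa$, we have $Z_i=\kappa^{-2}z(x_Q)M_i'(1+O(\epsilon_r))$, where $\epsilon_r\to0$ as $r\to0$. Multiply (17) by $z(x_Q)^\theta$ and sum over $Q$. Since $D_Q\ge0$, comparison with Step 2 proves *i*. It also gives
$$\lim_{r\to0}\ \limsup_{\kappa\to\infty}\ \kappa^{-2}\sum_QD_Q=0.\tag{18}$$

*Step 4: conclusion.* By (16), the $M_i'$ are bounded away from zero. By Proposition 2.1, all but $C_\varepsilon D_Q$ cities of $Q$ are $\varepsilon$-regular after rescaling, and these satisfy $|M_i'-M(h^*)|<\varepsilon$. Since $\varepsilon$ and $r$ are arbitrary, *iii* follows from (18), (3) and *i*.

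By (17), the number of cities in $Q$ is
$$(1+O(\varepsilon)+o(1))\,\frac{\kappa^2r^2\tau(x_Q)^2}{A(h^*)}+O(C_\varepsilon D_Q).$$
Sum against a continuous test function. Letting $\kappa\to\infty$, then $r\to0$, then $\varepsilon\to0$ proves *ii*. ∎

### B.4 Proof of Theorem 4

Write $\hat\theta_j=\Theta(\kappa_jh_j^*)$. At a matched vector, $e_j=0$ and $\varphi_j>0$ imply $\hat\theta_j>\theta_j$. Restrict the parameters to a compact neighborhood on which this inequality persists. The constants below are uniform on that neighborhood and do not depend on the torus.

Take any equilibrium, and put $n_j=\#S_j$ and $n_j^*=|X|/A(h_j^*)$. Let $M_j^*=\kappa_j^{-2}M(\kappa_jh_j^*)$, and let $y_{ji}$ be the supply of city $i$ in industry $j$ divided by $M_j^*$. The welfare $V^*$ is the value of (5) at $\Phi_j^*=n_j^*(M_j^*)^{\theta_j}$ and $F^*=\sum_j\varphi_jn_j^*$.

By Theorem 1, $D_j=n_j^*-\sum_iy_{ji}^{\hat\theta_j}\ge0$. By the arithmetic–geometric mean inequality, the function
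$$\Upsilon_j(y)=\frac{\theta_j}{\hat\theta_j}\,y^{\hat\theta_j}+1-\frac{\theta_j}{\hat\theta_j}-y^{\theta_j}$$
is nonnegative, and it is bounded away from zero for $y\le1/2$. We have
$$\frac{\Phi_j}{\Phi_j^*}-1=\Big(1-\frac{\theta_j}{\hat\theta_j}\Big)\Big(\frac{n_j}{n_j^*}-1\Big)-\frac1{n_j^*}\Big(\frac{\theta_j}{\hat\theta_j}D_j+\sum_i\Upsilon_j(y_{ji})\Big)$$
and
$$F\ge\sum_j\varphi_jn_j+\sum_{j<J}\varphi_j\,\#(S_{j+1}\setminus S_j).$$
Collect the losses in
$$\mathcal E=\sum_jD_j+\sum_{j,i}\Upsilon_j(y_{ji})+\sum_{j<J}\#(S_{j+1}\setminus S_j).$$
Applying $\log u\le u-1$ to each term of (5), we find a constant $c>0$ such that
$$\log\frac{\bar V}{V^*}\le\sum_je_j\Big(\frac{n_j}{n_j^*}-1\Big)-\frac{c\,\mathcal E}{|X|}.\tag{19}$$

We now bound the first sum. Take $R$ from Proposition 2.1, converted to common units of length, and then take $\varepsilon$ from Lemma A.5. There are $O(\mathcal E)$ cities with $y_{ji}\le1/2$. By Proposition 2.1, only $O(\mathcal E)$ of the others fail to be $\varepsilon$-regular, and the points farther than $R$ from $S_{j+1}$ have area $O(\mathcal E)$. Since $n_j^*=K_jn_{j+1}^*$, Lemma A.5 gives
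$$\Big|\frac{n_j}{n_j^*}-\frac{n_{j+1}}{n_{j+1}^*}\Big|=\frac{|n_j-K_jn_{j+1}|}{n_j^*}\le\frac{C\mathcal E}{|X|}.$$
By (6), the first sum in (19) equals $\sum_je_j(n_j/n_j^*-n_1/n_1^*)$. Therefore
$$\log\frac{\bar V}{V^*}\le\big(C'\max_j|e_j|-c\big)\frac{\mathcal E}{|X|}.$$

The $e_j$ are continuous in the parameters and vanish at the matched vector. So the factor in parentheses is negative on a smaller neighborhood. There $\bar V\le V^*$, and equality forces $\mathcal E=0$. In that case each industry forms a honeycomb of inradius $h_j^*$, by Theorem 1, and the sets $S_j$ are nested. Conversely, such a hierarchy has welfare $V^*$ by definition. ∎

## References

[1] M. J. Beckmann. City hierarchies and the distribution of city size. *Economic Development and Cultural Change* 6, 1958.

[2] M. Berliant. Central place theory. In *The New Palgrave Dictionary of Economics*, 2nd edition, 2008.

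[3] G. Blind. Über Unterdeckungen der Ebene durch Kreise. *Journal für die reine und angewandte Mathematik* 236, 1969.

[4] B. Bollobás and N. Stern. The optimal structure of market areas. *Journal of Economic Theory* 4:174–179, 1972.

[5] D. P. Bourne and R. Cristoferi. Asymptotic optimality of the triangular lattice for a class of optimal location problems. *Communications in Mathematical Physics* 387, 2021. arXiv:2012.12129.

[6] D. P. Bourne, M. A. Peletier and F. Theil. Optimality of the triangular lattice for a particle system with Wasserstein interaction. *Communications in Mathematical Physics* 329, 2014. arXiv:1212.6973.

[7] X. Chen and W. Xie. Asymptotic optimality of hexagonal layouts in Euclidean location–routing. arXiv:2611.38388, 2026.

[8] W. Christaller. *Die zentralen Orte in Süddeutschland*. Gustav Fischer, 1933.

[9] G. Fejes Tóth. Covering the plane by convex discs. *Acta Mathematica Academiae Scientiarum Hungaricae* 23, 1972.

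[10] G. Fejes Tóth. A stability criterion to the moment theorem. *Studia Scientiarum Mathematicarum Hungarica* 38, 2001.

[11] L. Fejes Tóth. *Lagerungen in der Ebene, auf der Kugel und im Raum*. Springer, 1953.

[12] M. Fujita, P. Krugman and T. Mori. On the evolution of hierarchical urban systems. *European Economic Review* 43, 1999.

[13] P. M. Gruber. Optimum quantization and its applications. *Advances in Mathematics* 186, 2004.

[14] W.-T. Hsu. Central place theory and city size distribution. *The Economic Journal* 122, 2012.

[15] W.-T. Hsu, T. J. Holmes and F. Morgan. Optimal city hierarchy: A dynamic programming approach to central place theory. *Journal of Economic Theory* 154:245–273, 2014.

[16] K. Ikeda, K. Murota and T. Akamatsu. Self-organization of Lösch's hexagons in economic agglomeration for core–periphery models. Technical Report METR 2011-15, University of Tokyo, 2011.

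[17] G. Lanzara and M. Santacesaria. Market areas in general equilibrium. arXiv:2110.15849.

[18] A. Lösch. *Die räumliche Ordnung der Wirtschaft*. Gustav Fischer, 1940.

[19] E. Oberfield, E. Rossi-Hansberg, P.-D. Sarte and N. Trachter. Plants in space. *Journal of Political Economy* 132, 2024.
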